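\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}

\begin{document}

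\title[Common small eigenvalues]{Small eigenvalues common to all closed octonionic and quaternionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $112$ is a Laplace eigenvalue of every closed manifold covered by the Cayley hyperbolic plane, and that $16n-8$ is an eigenvalue of every closed manifold covered by quaternionic hyperbolic $n$-space, $n\geq3$. No congruence condition is imposed. These numbers lie below the spectrum of the universal cover, so these geometries admit no sequence of closed manifolds with asymptotically optimal spectral gap.

Assuming the twisted weighted fundamental lemma, we show that $16n-8$ is exactly the largest first eigenvalue of a closed quaternionic hyperbolic manifold.

The eigenfunctions are theta lifts of Hilbert modular forms of level one. The main step shows that such a lift has a non-zero vector fixed by any prescribed compact open subgroup.
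\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\X$ be the quaternionic hyperbolic space $\mathbf{H}^n_{\mathbb{H}}$, $n\geq2$, or the Cayley hyperbolic plane $\mathbf{H}^2_{\mathbb{O}}$. These are the rank one symmetric spaces whose isometry groups have Kazhdan's property (T). We scale the metric so that the sectional curvature ranges over $[-4,-1]$. The spectrum of the Laplacian on $L^2(\X)$ is then $[\rho^2,\infty)$, where
\[
\rho=\left\{\begin{array}{ll}2n+1&\mbox{if }\X=\mathbf{H}^n_{\mathbb{H}}\\ 11&\mbox{if }\X=\mathbf{H}^2_{\mathbb{O}}\end{array}\right.\;.
\]
For a cocompact lattice $\Gamma<\mathrm{Isom}(\X)$, possibly with torsion, we write $\lambda_1(\Gamma)$ for the least positive Laplace eigenvalue of $\Gamma\backslash\X$.

\subsection{How large can the first eigenvalue be?}

Along a sequence of lattices with covolume tending to infinity one has $\limsup\lambda_1\leq\rho^2$. The sequence has \emph{asymptotically optimal spectral gap} if $\lambda_1\to\rho^2$. For hyperbolic surfaces the existence of such sequences was a conjecture of Buser, proved by Hide and Magee \cite{HM}. Sarnak's bass note problem \cite{Sar} asks, for a given symmetric space, which values $\lambda_1$ takes; see \cite{Mag} for arithmetic surfaces.

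For our spaces, Kostant's determination of the complementary series \cite{Kos} gives $\lambda_1\geq 8n$ in the quaternionic case and $\lambda_1\geq96$ in the octonionic case. Burger, Li and Sarnak \cite{BLS} showed how subgroups force eigenvalues below $\rho^2$ into the closure of the spectrum of the family of all congruence covers. Bergeron and Clozel \cite{BC} used Arthur's work to restrict the small eigenvalues of quaternionic congruence quotients to a finite list, and showed that these restrictions are optimal.

The existence statements in these works concern sufficiently deep congruence covers. They give no information on a prescribed lattice, for instance on a maximal one, and there are infinitely many commensurability classes. They therefore leave open whether an asymptotically optimal spectral gap can occur, and what the largest value of $\lambda_1$ is.

\subsection{Eigenvalues of every closed quotient}

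Our main result is that certain small eigenvalues are always present.

\begin{theoremintro}\label{thm:A}
Let $\Gamma<\mathrm{Isom}(\X)$ be any cocompact lattice.
\begin{enumerate}
\item If $\X=\mathbf{H}^2_{\mathbb{O}}$, then $112$ is an eigenvalue of $\Gamma\backslash\X$. In particular,
\[
96\leq\lambda_1(\Gamma)\leq112<\rho^2=121\;.
\]
\item If $\X=\mathbf{H}^n_{\mathbb{H}}$ and $n\geq3$, then $(2n+1)^2-s^2$ is an eigenvalue of $\Gamma\backslash\X$ for every odd integer $s$ with $5\leq s\leq2n-3$, and also for $s=3$ when $n$ is odd. In particular,
\[
8n\leq\lambda_1(\Gamma)\leq16n-8<\rho^2\;.
\]
\end{enumerate}
\end{theoremintro}

Thus none of these spaces has a sequence of closed quotients with asymptotically optimal spectral gap.

The quaternionic bound is sharp. Our proof of this uses Arthur parameters for inner forms of symplectic groups. Like the results of \cite{Art,Shin}, it is conditional on the twisted weighted fundamental lemma. No other theorem in this paper depends on that hypothesis.

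\begin{theoremintro}\label{thm:B}
Assume the twisted weighted fundamental lemma, and let $\X=\mathbf{H}^n_{\mathbb{H}}$ with $n\geq3$.
\begin{enumerate}
\item Every cocompact congruence lattice has $\lambda_1\in\{8n,\,16n-8\}$.
\item There is a tower of closed manifolds covered by $\X$, with injectivity radius tending to infinity, all of which have $\lambda_1=16n-8$.
\end{enumerate}
Hence the maximum of $\lambda_1$ over all closed quotients of $\X$ is $16n-8$.
\end{theoremintro}

\subsection{Transfer of Hilbert modular forms}

To treat both geometries together, we set $n=2$ for the Cayley plane and put
\[
\kappa=\left\{\begin{array}{ll}2&\mbox{(quaternions)}\\4&\mbox{(octonions)}\end{array}\right.\;,\qquad r=n+1\;,\qquad\nu=\kappa(r-2)\;,
\]
so that $\rho=\kappa r-1$. Every cocompact lattice is arithmetic. It is defined over a totally real field $k\neq\Q$ with a distinguished real place $w_0$ (Section \ref{sec:lattices}).

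We say that a cuspidal automorphic representation $\tau$ of $\PGL_2(\A_k)$ has \emph{type $\ell$} if it is unramified at every finite place, $\tau_{w_0}$ is the discrete series of weight $\ell$, and $\tau_w$ is the discrete series of weight $\kappa r$ at all other real places.

\begin{theoremintro}\label{thm:C}
Let $\ell$ be an even integer with $2\leq\ell\leq\nu$. Suppose that $\PGL_2(\A_k)$ has a cuspidal representation of type $\ell$. Then $\rho^2-(\ell-1)^2$ is an eigenvalue of $\Gamma\backslash\X$ for every cocompact lattice $\Gamma$ defined over $(k,w_0)$.
\end{theoremintro}

The hypothesis depends on the field alone. Theorem \ref{thm:A} follows once we construct the required forms over every totally real field other than $\Q$ (Proposition \ref{prop:forms}).

\subsection{Example: Low dimensions}

Theorem \ref{thm:A} gives the following eigenvalues.
\[
\begin{array}{c|c|c|c|c}
\X&\mathbf{H}^2_{\mathbb{O}}&\mathbf{H}^3_{\mathbb{H}}&\mathbf{H}^4_{\mathbb{H}}&\mathbf{H}^5_{\mathbb{H}}\\\hline
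\rho^2&121&49&81&121\\
\mbox{eigenvalues}&112&40&56&72,\ 96,\ 112
\end{array}
\]
For the Cayley plane the eigenfunction comes from a cusp form of weight $(4,12,\ldots,12)$. We do not know whether the bound $112$ is attained by $\lambda_1$.

We also do not settle the case of $\mathbf{H}^2_{\mathbb{H}}$. There Theorem \ref{thm:C} gives the eigenvalue $24$ whenever $k$ has a level one cusp form of weight $(2,6,\ldots,6)$, but our construction does not provide such a form.

\subsection{Methods}

We lift $\tau$ through the dual pair formed by $\PGL_2$ and the automorphism group $G$ of a Jordan algebra. In the octonionic case this is the pair $\PGL_2\times F_4$ in $E_7$. For the compact form of $F_4$ over $\Q$, the associated theta series were introduced by Elkies and Gross \cite{EG}, using Kim's modular form \cite{Kim}. Shan \cite{Shan} proved the non-vanishing of the lift in that setting by computing its $\Spin_9$-period, through an exceptional Siegel--Weil formula.

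We adopt Shan's strategy of detecting the lift by this period. Section \ref{sec:period} derives the period formula over any $k\neq\Q$, for the non-compact form, from the classical Siegel--Weil formula.

The lift must then be shown to survive at the level of $\Gamma$, whose local closures can be arbitrarily small and need not lie in hyperspecial subgroups. Proposition \ref{prop:local} shows that the local period does not vanish on the translates of the vectors fixed by \emph{any} compact open subgroup. For $F_4$ this is related to the description of the local lifts by Karasiewicz and Savin \cite{KaS}, which we do not need.

Section \ref{sec:forms} constructs the cusp forms as Rankin--Cohen brackets. Section \ref{sec:sharp} proves Theorem \ref{thm:B}. Its main point is that the eigenvalue $8n$ forces the existence of a totally imaginary quadratic extension of $k$ with restricted ramification.

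\section{Background}

We write $\A$ for the adeles of $k$ and $[R]=R(k)\backslash R(\A)$. At a finite place $v$ we have the ring of integers $\oo_v$, a uniformizer $\varpi$ and the residue cardinality $q$. We fix a character $\psi$ of $k\backslash\A$ with $\psi_w(x)=e^{2\pi ix}$ at each real place. In $\GL_2$ we use the Borel subgroup $B$, its unipotent radical $N_0$, and the elements
\[
\bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\ba(t)=\diag(t,1),\qquad\bm(\alpha)=\diag(\alpha,\alpha^{-1})\;.
\]
The letter $B$ also denotes the corresponding subgroups of $\SL_2$ and $\PGL_2$. For Kneser's theorem, the Hasse principle and strong approximation we refer to \cite{PR}.

\subsection{Arithmetic lattices}\label{sec:lattices}

Let $C$ be a totally definite composition algebra of dimension $2\kappa$ over a totally real field $k$. Let $J$ be the space of hermitian $r\times r$ matrices over $C$, and let $\Omega\subset J$ be the variety of elements of rank one. We denote by $e_1\in\Omega$ the first diagonal matrix unit.

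Let $M$ be the identity component of the group of linear maps $m$ of $J$ that multiply the Jordan determinant by a scalar $\mathrm{sim}(m)$. Geometrically, it acts transitively on $\Omega$.

Choose $c_1=1,c_2,\ldots,c_r\in k$, positive at all real places, except that $c_r$ is negative at one place $w_0$. Put
\[
T(X)=\sum_{i}c_iX_{ii}\;,\qquad G=\{m\in M\;:\;T\circ m=T\}\;.
\]
Then $G$ is the automorphism group of an isotope of $J$ with trace form $T$. It is adjoint of type $C_r$ or $F_4$, and $\mathrm{sim}$ is trivial on it. We have $G(k_{w_0})=\mathrm{Isom}(\X)$, and $G(k_w)$ is compact at the other real places. Let $\Gt$ be its simply connected cover.

By \cite{Cor,GrS}, every lattice $\Gamma<\mathrm{Isom}(\X)$ is arithmetic. The classification of groups of types $C$ and $F_4$ over number fields shows that its algebraic group is of the form just described; for $F_4$ one uses that Albert algebras over number fields are reduced. Since $G$ is adjoint, $\Gamma\subset G(k)$. Thus
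\begin{equation}\label{eq:level}
\Gamma\subset G(k)\cap\prod_{v<\infty}K_v
\end{equation}
for some compact open subgroups $K_v<G(k_v)$, with $K_v=G(\oo_v)$ for almost all $v$. If $k=\Q$, then $G$ is isotropic by Meyer's theorem. So $k\neq\Q$ when $\Gamma$ is cocompact, and we assume this from now on.

We call $\Gamma$ a \emph{congruence lattice} if it contains the image of a principal congruence subgroup of $\Gt(k)$. We stress that \eqref{eq:level} holds for all lattices.

\subsubsection{The stabilizer of an idempotent}

The variety $\Omega^1=\{X\in\Omega:T(X)=1\}$ consists of the primitive idempotents of the isotope. It is homogeneous under $\Gt$, with simply connected stabilizers. By Kneser's theorem,
\begin{equation}\label{eq:transitive}
\Omega^1(k_v)=\Gt(k_v)\,e_1\qquad\mbox{for all finite }v\;.
\end{equation}

Let $U=C^n$, with the quadratic form $Q(u)=\sum_{i=2}^rc_i\,u_i\bar u_i$. It has dimension $2\kappa n\geq8$ and trivial discriminant. It is definite at the real places other than $w_0$, so it is anisotropic over $k$. The elements of $\Omega$ with $X_{11}=a\neq0$ are
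\[
X(a,u)=\begin{pmatrix}a&u^*\\u&a^{-1}uu^*\end{pmatrix},\quad u\in U\;,\qquad\mbox{and}\qquad T(X(a,u))=a+\frac{Q(u)}a\;.
\]

In the quaternionic case, let $H<\Gt$ be the unitary group of $\diag(c_2,\ldots,c_r)$. In the octonionic case, let $H$ be the stabilizer of $e_1$, which is a form of $\Spin_9$. Then $H$ is simply connected and anisotropic. It acts on $U$ by the standard or the spin representation, preserving $Q$, and $hX(a,u)=X(a,hu)$.

For $t\neq0$, the quadric $U_t=\{Q=t\}$ is homogeneous under $H$. The stabilizers are forms of $\Sp_{2n-2}$ or $\Spin_7$.

\subsection{The minimal representation}

Let $\mathbf{E}$ be the adjoint group attached to $J$ by the Koecher--Tits construction. It has type $D_{2r}$ or $E_7$, and a parabolic subgroup $MN$ with $N\cong J$. The action of $M$ on $J$ considered above is its action on the dual of $N$, under the trace pairing $\langle\,,\rangle$.

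We use the minimal representation $\Pi=\otimes'_v\Pi_v$ of $\mathbf{E}(\A)$ through the following properties.

\begin{enumerate}
\item[(M1)] The space $\Pi_v$ of smooth vectors consists of functions on $\Omega(k_v)$, and evaluation at a point is continuous. For $Y\in N(k_v)$ and $m\in M(k_v)$,
\[
(Yf)(X)=\psi_v(\langle X,Y\rangle)f(X)\;,\qquad(mf)(X)=|\mathrm{sim}(m)|^{-\kappa/2}f(m^{-1}X)\;.
\]

\item[(M2)] For finite $v$, the space $\Pi_v$ contains $C_c^\infty(\Omega(k_v))$. Each $f\in\Pi_v$ is locally constant and has bounded support in $J(k_v)$, and $f(tX)=O(|t|^{1-\kappa})$ as $t\to0$ for each $X$. For almost all $v$, the spherical vector $f_v^0$ is supported in $J(\oo_v)$, and
\[
f^0_v(\varpi^jX)=1+q^{\kappa-1}+\cdots+q^{j(\kappa-1)}\qquad(X\mbox{ primitive},\ j\geq0)\;.
\]

\item[(M3)] For real $w$, the space $\Pi_w$ contains the holomorphic representation of scalar weight $\kappa$ of the identity component of $\mathbf{E}(k_w)$. Its lowest weight vector is $e^{-2\pi\,\mathrm{tr}X}$ on the positive semidefinite half $\Omega^+_w$ of $\Omega(k_w)$, and zero on $-\Omega_w^+$.

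\item[(M4)] There is an equivariant map $\theta$ from $\Pi$ to automorphic forms on $\mathbf{E}(\A)$, with Fourier expansion
\[
\theta(f)(g)=\theta(f)_N(g)+\sum_{X\in\Omega(k)}(gf)(X)\;,
\]
where $\theta(f)_N$ is the constant term along $N$.
\end{enumerate}

In the quaternionic case $\Pi$ is the theta lift of the trivial representation of the norm one group $C^1$, extended to similitudes in the usual way. Its vectors come from Schwartz functions $\phi$ on $C^r$ by the formula $f(xx^*)=\int_{C^1}\phi(xa)\,da$, and (M1)--(M4) are read off from the Schr\"odinger model.

In the octonionic case, see \cite{HS,GS} for the automorphic realization and its Fourier expansion, \cite{KoS} for the local models, and \cite{SW} for the spherical vector. Here $\mathbf{E}$ splits at every finite place. So $\Pi_v$ is spanned by the $MN$-translates of the spherical vector, which gives the support and growth statements in (M2).

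\subsubsection{Two dual pairs}

The diagonal entries of $J$ determine $r$ commuting homomorphisms $\SL_2\to\mathbf{E}$ \cite[Section 2]{KoS}. We normalize the $i$-th one so that $\bn(b)$ acts by $\psi(bc_iX_{ii})$. Taking the first of them, the diagonal of the others, and the scalars of $M$, we obtain a homomorphism to $\mathbf{E}$ from
\[
L=\{(g_1,g_2)\in\GL_2\times\GL_2\;:\;\det g_1=\det g_2\}/\mathbb{G}_m\;.
\]
Its image commutes with $H$, and the image of the diagonal $\PGL_2<L$ commutes with $G$. By (M1),
\begin{equation}\label{eq:action}
\begin{aligned}
\big((\bn(b_1),\bn(b_2))f\big)(X)&=\psi\big(b_1X_{11}+b_2(T(X)-X_{11})\big)f(X)\;,\\
\big((1,\bm(\alpha))f\big)(X(a,u))&=|\alpha|^{\kappa n}f(X(a,\alpha u))\;,\\
(\ba(t)f)(X)&=|t|^{\kappa r/2}f(tX)\;.
\end{aligned}
\end{equation}

At a real place $w$, put $T_w^+(X)=\sum_i|c_i|_wX_{ii}$. Its stabilizer $K_w$ in $G(k_w)$ is a maximal compact subgroup, equal to $G(k_w)$ for $w\neq w_0$. Let $f_w^0$ be the function $e^{-2\pi T_w^+}$ on $\Omega_w^+$, extended by zero. It is a multiple of an $M$-translate of the vector in (M3), and it is $K_w$-invariant.

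The group $\SO(2)$ in the $i$-th copy of $\SL_2$ acts on $f_w^0$ with weight $\kappa\,\mathrm{sgn}_w(c_i)$. So $f_w^0$ has weight $\kappa$ for the first factor of $L$. For the diagonal $\PGL_2$ it has weight $\nu$ at $w_0$, and $\kappa r$ at the other real places.

\section{A period of the theta lift}\label{sec:period}

Throughout this section, $f=\otimes f_v\in\Pi$ satisfies $f_w=f_w^0$ at all real places. For a cusp form $\varphi$ on $\PGL_2(\A)$, its theta lift is the function
\[
\Theta(f,\varphi)(h)=\int_{[\PGL_2]}\theta(f)(gh)\,\overline{\varphi(g)}\,dg
\]
on $[G]$. We compute its integral over the compact space $[H]$, which we give volume $1$.

\subsection{Siegel--Weil formulas}

\begin{lemma}\label{lem:SW}
Let $a\in k^\times$, and let $\omega$ be the Weil representation of $\SL_2(\A)$ attached to the form $Q/a$. For every Schwartz function $\phi$ on $U(\A)$,
\[
\int_{[H]}\sum_{u\in U(k)}\phi(h^{-1}u)\,dh=\sum_{\gamma\in B(k)\backslash\SL_2(k)}(\omega(\gamma)\phi)(0)\;.
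\]
\end{lemma}

\begin{proof}
Let $t\in k^\times$. The group $H(k_v)$ is transitive on $U_t(k_v)$ for every $v$. At finite places this follows from Kneser's theorem. At real places it holds because $U_t(k_v)$ is connected or empty. The Hasse principle for the simply connected stabilizer then shows that $H(k)$ is transitive on $U_t(k)$. By Hasse--Minkowski, $U_t(k)$ is empty only if $U_t(\A)$ is.

Both $H$ and the stabilizers have Tamagawa number $1$ \cite{Kot}. Hence the left side equals
\[
\phi(0)+\sum_{t\neq0}\int_{U_t(\A)}\phi\,d\mu_t\;,
\]
where $\mu_t$ is the Tamagawa measure. Since $Q$ is definite at a real place and $\dim U>4$, this is Weil's expression for the right side \cite{Wei}.
\end{proof}

For a function on $L(\A)$, we call its Fourier coefficient along $(\bn(b),1)$ with respect to $\psi(ab)$ its \emph{$a$-th coefficient}.

\begin{lemma}\label{lem:vanish}
Let $F$ be a continuous function on $L(\A)$ that is left invariant under $\SL_2(k)\times1$. Suppose that it has non-zero weight under $\SO(2)\times1$ at some real place, and that its $a$-th coefficient vanishes for all $a\neq0$. Then $F=0$.
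\end{lemma}

\begin{proof}
The function is left invariant under $\SL_2(k)$ and $N_0(\A)$ in the first factor. These generate a dense subgroup of $\SL_2(\A)$. So $F$ is invariant under the normal subgroup $\SL_2(\A)\times1$, and the weight forces it to vanish.
\end{proof}

For $g\in L(\A)$, define
\[
P(g)=\int_{[H]}\theta(f)(gh)\,dh\;,\qquad P^0(g)=\int_{k\backslash\A}P\big((1,\bn(b))g\big)\,db\;.
\]

\begin{proposition}\label{prop:Eis}
For $a\neq0$, the $a$-th coefficient of $P^0$ is $(gf)(ae_1)$. Moreover,
\[
P^0\big((1,\bm(\alpha))g\big)=|\alpha|^{\kappa n}P^0(g)\;,\qquad P(g)=\sum_{\gamma\in B(k)\backslash\SL_2(k)}P^0\big((1,\gamma)g\big)\;.
\]
\end{proposition}

\begin{proof}
By (M4), the $a$-th coefficient of $g\mapsto\theta(f)(gh)$ is
\[
\theta_a(g,h)=\sum_{u\in U(k)}(gf)\big(X(a,h^{-1}u)\big)\;.
\]
Since $Q$ is anisotropic, only $u=0$ survives integration over $(1,\bn(b))$. This gives the first claim. The second follows from \eqref{eq:action} and Lemma \ref{lem:vanish}, applied to the difference of the two sides. Since $\kappa n>2$, the series in the third claim converges absolutely and locally uniformly.

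Fix $g$ and $a$, and put $\phi(u)=(gf)(X(a,u))$. This is a Schwartz function on $U(\A)$. At finite places this follows from (M2). At real places, the Iwasawa decomposition of $L$ shows that it is a Gaussian times a quadratic exponential, or zero.

We claim that for all $g_2\in\SL_2(\A)$,
\begin{equation}\label{eq:FJ}
\theta_a\big((1,g_2)g,h\big)=\sum_{u\in U(k)}(\omega(g_2)\phi)(h^{-1}u)\;.
\end{equation}
Both sides are continuous and left $\SL_2(k)$-invariant in $g_2$. They agree on $B(\A)$ by \eqref{eq:action}, because $Q/a$ has dimension $2\kappa n$ and trivial discriminant. The set $\SL_2(k)B(\A)$ is dense in $\SL_2(\A)$, by weak approximation on $\mathbb{P}^1$. This proves \eqref{eq:FJ}.

Taking constant terms in $g_2$ in \eqref{eq:FJ} gives $(\omega(g_2)\phi)(0)=((1,g_2)gf)(ae_1)$. By Lemma \ref{lem:SW}, the $a$-th coefficient of $P$ at $g$ is therefore
\[
\sum_{\gamma\in B(k)\backslash\SL_2(k)}\big((1,\gamma)gf\big)(ae_1)\;.
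\]
This is also the $a$-th coefficient of the series in the statement. Lemma \ref{lem:vanish} completes the proof.
\end{proof}

\subsection{Unfolding}

Let $\tau$ be a cuspidal representation of type $\ell$. Let $\varphi\in\tau$ be a pure tensor that is spherical at all finite places, and let $W=\prod_vW_v$ be its $\psi$-Whittaker function. Define
\[
Z_v(f_v)=\int_{N_0(k_v)\backslash\PGL_2(k_v)}(gf_v)(e_1)\,\overline{W_v(g)}\,dg\;.
\]

At a finite place, let $\{\alpha,\alpha^{-1}\}$ be the Satake parameter of $\tau_v$. By \cite{GJ} we have $|\alpha|^{\pm1}\leq q^{1/4}$. We normalize $W_v$ so that
\begin{equation}\label{eq:Whit}
W_v(\ba(\varpi^{j-e}))=q^{-j/2}\sigma_j\;,\qquad\sigma_j=\alpha^j+\alpha^{j-2}+\cdots+\alpha^{-j}\qquad(j\geq0)\;.
\end{equation}
The value is zero for $j<0$. The integer $e$ depends only on the conductor of $\psi_v$, and vanishes for almost all $v$. The numbers $\sigma_j$ are real, since $\tau_v$ is unitary and self-dual.

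We have $\rho/2+1-\kappa=(\nu+1)/2\geq3/2$. With (M2) and \eqref{eq:action}, this shows that $Z_v$ converges absolutely, and that for almost all $v$,
\begin{equation}\label{eq:unram}
Z_v(f_v^0)=\sum_{j\geq0}q^{-j\rho/2}\big(1+q^{\kappa-1}+\cdots+q^{j(\kappa-1)}\big)\sigma_j=1+O(q^{-5/4})\;.
\end{equation}
The same estimate holds for the integral of the absolute value. At real places, convergence is clear from \eqref{eq:action}.

\begin{proposition}\label{prop:period}
Up to a positive constant depending on the measures,
\[
\int_{[H]}\Theta(f,\varphi)(h)\,dh=\prod_vZ_v(f_v)\;,
\]
and the product converges absolutely.
\end{proposition}

\begin{proof}
The left side is $\int_{[\PGL_2]}P(g,g)\overline{\varphi(g)}\,dg$. Since $P^0$ is left invariant under $\SL_2(k)\times1$, Proposition \ref{prop:Eis} gives
\[
P(g,g)=\sum_{\gamma\in B(k)\backslash\PGL_2(k)}P^0(\gamma g,\gamma g)\;.
\]

We check that this may be unfolded. Let $y(g)=|t|$ when $g$ has Iwasawa component $\ba(t)$, and let $\widehat y(g)=\sup_{\gamma\in\PGL_2(k)}y(\gamma g)$. The group $\A^\times/k^\times\A^{\times2}$ is compact. So left translations by $\ba(k^\times)$ and by $1\times B(\A)<1\times\SL_2(\A)$ move the second coordinate of $(g,g)$ into a fixed compact set. Proposition \ref{prop:Eis} and the moderate growth of $P$ now give
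\[
|P^0(g,g)|\ll y(g)^{\kappa n/2}\,\widehat y(g)^A
\]
for some $A$. The cusp form $\varphi$ decays faster than any power of $\widehat y$, and $\kappa n/2>1$. Hence $P^0(g,g)\overline{\varphi(g)}$ is integrable on $B(k)\backslash\PGL_2(\A)$, and its integral equals the period.

Now integrate over $[N_0]$. We have $P^0(\bn(b)g,\bn(b)g)=P^0(\bn(b)g,g)$. By cuspidality of $\varphi$ and Proposition \ref{prop:Eis}, the result is
\[
\sum_{a\in k^\times}(gf)(ae_1)\,\overline{W(\ba(a)g)}=\sum_{a\in k^\times}(\ba(a)gf)(e_1)\,\overline{W(\ba(a)g)}\;.
\]
The sum unfolds to the integral of $(gf)(e_1)\overline{W(g)}$ over $N_0(\A)\backslash\PGL_2(\A)$. This integral converges absolutely by \eqref{eq:unram}, and it factors as stated.
\end{proof}

\section{Local analysis}

\subsection{Fixed vectors of compact open subgroups}

The next proposition is what makes Theorem \ref{thm:C} independent of the lattice.

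\begin{proposition}\label{prop:local}
Let $v$ be finite, and let $K_v<G(k_v)$ be any compact open subgroup. There exist a $K_v$-invariant vector $f\in\Pi_v$ and an element $h\in\Gt(k_v)$ with $Z_v(hf)\neq0$.
\end{proposition}

\begin{proof}
The form $Q$ has dimension at least $8$, so it represents $-1$ over $k_v$. By the formula $T(X(1,u))=1+Q(u)$, there is a point $X_0\in\Omega(k_v)$ at which $T$ vanishes and is a submersion. Choose a $K_v$-stable lattice $\Lambda\subset J(k_v)$, and scale $X_0$ so that it lies in $\Lambda\setminus\varpi\Lambda$.

We first choose $f$. For $0<|z|<q^{3/2}$, the integral
\[
\beta_z(f)=\int_{k_v^\times}f(tX_0)\,|t|^{\rho/2}z^{v(t)}\,d^\times t
\]
converges absolutely by (M2). Since $T(X_0)=0$, the formulas \eqref{eq:action} give
\[
\beta_z(\bn(b)\ba(t)f)=|t|^{1/2}z^{-v(t)}\beta_z(f)\;.
\]
So $f\mapsto(g\mapsto\beta_\alpha(gf))$ is a $\PGL_2(k_v)$-map from $\Pi_v^{K_v}$ to the unramified principal series with Satake parameter $\{\alpha,\alpha^{-1}\}$. That representation is irreducible, because $\alpha^2\neq q^{\pm1}$.

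The map is not zero. Indeed, the characteristic function of $\Omega(k_v)\cap(\Lambda\setminus\varpi\Lambda)$ lies in $\Pi_v^{K_v}$ by (M2), and $\beta_\alpha$ takes the value $\mathrm{vol}(\oo_v^\times)$ on it. The map is therefore onto. Averaging a preimage of the spherical vector over $\PGL_2(\oo_v)$, we obtain a vector $f$ that is invariant under $K_v\times\PGL_2(\oo_v)$ and has $\beta_\alpha(f)\neq0$.

We now choose $h$. There are points $X_j\in\Omega(k_v)$, defined for all large $j$, with $T(X_j)=\varpi^j$ and $X_j\to X_0$. By \eqref{eq:transitive}, we have $\varpi^{-j}X_j=h_j^{-1}e_1$ for some $h_j\in\Gt(k_v)$. The vector $f$ is fixed by a compact open subgroup of $M(k_v)$. This subgroup commutes with scalars, and its orbit through $X_0$ is open in $\Omega(k_v)$. So for large $j$,
\[
f(tX_j)=f(tX_0)\qquad\mbox{for all }t\in k_v^\times\;.
\]

Write $\beta_z(f)=\sum_ib_iz^i$. The coefficients $b_i$ vanish for $i\ll0$. Since $h_jf$ is $\PGL_2(\oo_v)$-invariant, \eqref{eq:Whit} gives for large $j$
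\[
Z_v(h_jf)=\int_{k_v^\times}f(t\varpi^{-j}X_0)\,\overline{W_v(\ba(t))}\,|t|^{(\rho-1)/2}\,d^\times t=C_j\sum_ib_i\,\sigma_{i+j+e}\;,
\]
with $C_j>0$. Put $j'=j+e+1$. The last sum equals
\[
\frac{\alpha^{j'}\beta_\alpha(f)-\alpha^{-j'}\beta_{1/\alpha}(f)}{\alpha-\alpha^{-1}}\quad\mbox{if }\alpha^2\neq1\;,\qquad
\alpha^{j'-1}\Big(j'\beta_\alpha(f)+\sum_iib_i\alpha^i\Big)\quad\mbox{if }\alpha^2=1\;.
\]
Since $\beta_\alpha(f)\neq0$, neither expression vanishes for two consecutive values of $j$.
\end{proof}

\subsection{Real places}

Suppose that $2\leq\ell\leq\nu$. At each real place we take $\varphi_w$ to have the same weight as $f_w^0$. At $w_0$ this is possible because $\nu=\ell+2j$ for an integer $j\geq0$.

\begin{lemma}\label{lem:real}
We have $Z_w(f_w^0)\neq0$ at every real place $w$.
\end{lemma}

\begin{proof}
Up to a positive constant,
\[
Z_w(f_w^0)=\int_0^\infty t^{\kappa r/2-1}e^{-2\pi t}\,\overline{W_w(\ba(t))}\,d^\times t\;.
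\]
For $w\neq w_0$ we may take $W_w(\ba(t))=t^{\kappa r/2}e^{-2\pi t}$, and the integral is positive.

At $w_0$ we may take $W_{w_0}(\ba(t))=t^{\ell/2}L_j^{(\ell-1)}(4\pi t)e^{-2\pi t}$, where $L_j^{(\ell-1)}$ is a Laguerre polynomial. With $b=(\kappa r+\ell)/2-1$, the integral is a positive multiple of
\[
\int_0^\infty x^{b-1}e^{-x}L_j^{(\ell-1)}(x)\,dx=\frac{\Gamma(b)}{j!}\prod_{i=0}^{j-1}(\ell-b+i)\;.
\]
Here $\ell-b=1-\kappa-j$, so each factor of the product is at most $-\kappa$.
\end{proof}

Let $\mathcal{C}_G$ be the Casimir element of $G(k_{w_0})$ that acts on functions on $\X$ as $\mathrm{div\,grad}$. Let $\mathcal{C}$ be the Casimir element of $\PGL_2(k_{w_0})$ that acts in weight $\nu$, in the coordinates $\bn(x)\ba(y)$, as
\[
y^2(\partial_x^2+\partial_y^2)-i\nu y\,\partial_x\;.
\]
On the discrete series of weight $\ell$, the element $4\mathcal{C}+1$ acts by $(\ell-1)^2$.

\begin{lemma}\label{lem:Casimir}
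We have $\mathcal{C}_Gf_{w_0}^0=(4\mathcal{C}+1-\rho^2)f_{w_0}^0$.
\end{lemma}

\begin{proof}
Both sides vanish on $-\Omega^+_{w_0}$. Fix $X\in\Omega_{w_0}^+$. Put $t=T(X)$, and regard $p(h)=T^+_{w_0}(h^{-1}X)$ as a function on $\X=G(k_{w_0})/K_{w_0}$. We claim that
\begin{equation}\label{eq:p}
|\mathrm{grad}\,p|^2=4(p^2-t^2)\;,\qquad\mathrm{div\,grad}\,p=4\kappa r\,p-4\nu t\;.
\end{equation}

For $X=e_1$ we have $p=\cosh2\delta$, where $\delta$ is the distance to the totally geodesic hyperplane stabilized by $H(k_{w_0})$. The volume density in this coordinate is $\sinh^{2\kappa-1}\delta\,\cosh^{2\kappa n-1}\delta$. So
\[
\mathrm{div\,grad}\,p=4p+2(2\kappa-1)(p+1)+2(2\kappa n-1)(p-1)=4\kappa r\,p-4\nu\;,
\]
and \eqref{eq:p} holds for $e_1$. It then holds on the open subset $\R_{>0}\,G(k_{w_0})e_1$ of $\Omega_{w_0}^+$. Both identities are polynomial in $X$, and $\Omega^+_{w_0}$ is a connected analytic manifold. This proves the claim.

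Now consider the function
\[
F=(\bn(x)\ba(y)hf_{w_0}^0)(X)=y^{\kappa r/2}e^{2\pi ixt-2\pi yp}\qquad(y>0)\;.
\]
From \eqref{eq:p} and direct differentiation,
\begin{align*}
\mathcal{C}_GF&=\big(16\pi^2y^2(p^2-t^2)-8\pi y(\kappa rp-\nu t)\big)F\;,\\
4\mathcal{C}F&=\big(16\pi^2y^2(p^2-t^2)-8\pi y(\kappa rp-\nu t)+\kappa r(\kappa r-2)\big)F\;.
\end{align*}
Since $\kappa r(\kappa r-2)=\rho^2-1$, the lemma follows on evaluating at the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Let $K_v$ be as in \eqref{eq:level}, and let $\varphi\in\tau$ be the vector chosen above. By \eqref{eq:unram}, there is a finite set $S$ of finite places outside which $f_v^0$ is $K_v$-invariant and $Z_v(f_v^0)\neq0$. For $v\in S$, take $f_v$ and $h_v$ from Proposition \ref{prop:local}. At all other places take $f_v=f_v^0$ and $h_v=1$. Put $f=\otimes f_v$ and $h_S=(h_v)\in\Gt(\A)$.

The function $\Phi=\Theta(f,\varphi)$ on $[G]$ is right invariant under $K_v$ for every place $v$. By Proposition \ref{prop:period} and Lemma \ref{lem:real},
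\[
\int_{[H]}\Phi(hh_S)\,dh=\int_{[H]}\Theta(h_Sf,\varphi)(h)\,dh\neq0\;.
\]
So $\Phi$ does not vanish on the image of $\Gt(\A)$. By strong approximation for $\Gt$, it does not vanish on $G(k_{w_0})$. By \eqref{eq:level}, its restriction to $G(k_{w_0})$ is a non-zero smooth function on $\Gamma\backslash\X$.

Finally, Lemma \ref{lem:Casimir} and integration by parts give
\[
-\mathcal{C}_G\Phi=\big(\rho^2-(\ell-1)^2\big)\Phi\;.
\]
This proves Theorem \ref{thm:C}.\qed

\section{Cusp forms of level one}\label{sec:forms}

\subsection{Rankin--Cohen brackets}

\begin{proposition}\label{prop:forms}
Let $k\neq\Q$ be totally real, and let $\ell\leq\nu$ be even. Suppose that $\ell\geq6$, or that $\ell=4$ and $4$ divides $\kappa r$. Then $\PGL_2(\A)$ has a cuspidal representation of type $\ell$.
\end{proposition}

\begin{proof}
Since $k\neq\Q$, there is a holomorphic Eisenstein series of parallel weight $2$, level one and trivial central character, whose constant term is a non-zero multiple of $\zeta_k(-1)\neq0$ \cite[Section 3]{Shim}. Let
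\[
\E=a_0+\sum_{\xi\gg0}a_\xi\,e^{2\pi i\,\mathrm{Tr}(\xi z)}\;,\qquad a_0\neq0\;,
\]
be its restriction to one connected component of the Hilbert modular variety of $\PGL_2$ of level one. It is not constant. Fix $\xi\gg0$ of least trace with $a_\xi\neq0$.

Put $\mu=(\kappa r-\ell)/2\geq2$ and $d=[k:\Q]-1\geq1$. Let $\boldsymbol\mu$ be the multi-index with entry $0$ at $w_0$ and $\mu$ at the other real places. For forms $F_1,F_2$ of parallel weights $\ell_1,\ell_2$, the Rankin--Cohen bracket is
\[
[F_1,F_2]=\sum_{0\leq\mathbf{i}\leq\boldsymbol\mu}(-1)^{|\mathbf{i}|}\prod_{w\neq w_0}\binom{\ell_1+\mu-1}{\mu-i_w}\binom{\ell_2+\mu-1}{i_w}\;\partial^{\mathbf{i}}F_1\;\partial^{\boldsymbol\mu-\mathbf{i}}F_2\;.
\]
It is modular for the same group, of weight $\ell_1+\ell_2$ at $w_0$ and $\ell_1+\ell_2+2\mu$ elsewhere \cite{CKR}.

By the minimality of $\xi$, only the terms $\mathbf{i}=0$ and $\mathbf{i}=\boldsymbol\mu$ contribute to the $\xi$-th Fourier coefficients of $[\E,\E]$ and $[\E,\E^2]$. After division by $(2\pi i\xi)^{\boldsymbol\mu}$, these coefficients are respectively
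\[
a_0a_\xi\,(\mu+1)^d\big(1+(-1)^{\mu d}\big)\;,\qquad
a_0^2a_\xi\left(2(\mu+1)^d+(-1)^{\mu d}\binom{\mu+3}{3}^d\right)\;.
\]
The first is non-zero when $\mu$ is even. The second is always non-zero, since $\binom{\mu+3}3>2(\mu+1)$ for $\mu\geq2$.

If $\ell=4$ and $4\mid\kappa r$, then $\mu$ is even, and we take the form $[\E,\E]$. If $\ell\geq6$, we take $\E^{(\ell-6)/2}[\E,\E^2]$. In each case we obtain a non-zero form of weight $(\ell,\kappa r,\ldots,\kappa r)$. It is cuspidal, because its weight is not parallel. Extend it by zero to the other components. Any irreducible constituent of the resulting automorphic representation has type $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

For the Cayley plane we have $\nu=4$ and $\kappa r=12$. Proposition \ref{prop:forms} and Theorem \ref{thm:C}, with $\ell=4$, give the eigenvalue $11^2-3^2=112$.

In the quaternionic case we have $\nu=2n-2$ and $\kappa r=2n+2$. The same results apply to $\ell=s+1$ for each $s$ in the statement. The value $s=2n-3$ is among these for every $n\geq3$, and it gives the eigenvalue $16n-8$. The lower bounds are Kostant's.\qed

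\section{Sharpness in the quaternionic case}\label{sec:sharp}

In this section $\X=\mathbf{H}^n_{\mathbb{H}}$ with $n\geq3$, and we assume the twisted weighted fundamental lemma. The group $\Gt$ is an anisotropic inner form of $\Sp_{2n+2}$, so all its automorphic representations are cuspidal.

Suppose that a congruence quotient has an eigenvalue in the interval $(0,16n-8)$. By \cite{Kos}, it equals $\rho^2-s^2$ with
\[
2n-3<s\leq2n-1\;.
\]
It gives an irreducible automorphic representation $\pi$ of $\Gt(\A)$ whose component $\pi_{w_0}$ is spherical. This component is the Langlands quotient of the representation induced from the character $\mathrm{Nrd}^{s/2}\otimes1$ of the Levi subgroup $\mathbb{H}^\times\times\Sp(n-1)$. In the standard representation of the dual group, its infinitesimal character is the multiset
\[
\mathcal{A}=\Big\{\pm\frac{s+1}2,\ \pm\frac{s-1}2,\ \pm(n-1),\ldots,\pm1,\ 0\Big\}\;.
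\]

\subsection{Arthur parameters and $L$-functions}

We write $S_d$ for the irreducible $d$-dimensional representation of $\SL_2(\C)$. We need two known results. The first follows from Arthur's classification \cite{Art,AGIKMS} and the stabilization of the trace formula; see \cite[Section 4]{BC} and \cite{Shin}.

\begin{theorem}\label{thm:Arthur}
There is a self-dual formal sum $\Psi=\boxplus_i\,\tau_i\boxtimes S_{d_i}$, with $\tau_i$ unitary cuspidal on $\GL_{m_i}(\A)$ and $\sum m_id_i=2n+3$, which matches the Satake parameters of $\pi$ at almost all places and its infinitesimal characters at the real places. The localization $\Psi_{w_0}$ is an orthogonal representation of $W_\R\times\SL_2(\C)$.
\end{theorem}

The second concerns the complete standard $L$-function $L(z,\pi\times\chi)$ of the doubling method, for a Hecke character $\chi$ of finite order.

\begin{theorem}[Yamana \cite{Yam}]\label{thm:Yamana}
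\begin{enumerate}
\item The local factors have no zeros, and are multiplicative with respect to the Langlands classification.
\item If $\chi^2\neq1$, then $L(z,\pi\times\chi)$ is entire.
\item If $\chi^2=1$ and $L(z,\pi\times\chi)$ has a pole at $z=n+1$, then $\pi$ has a non-zero theta lift to the isometry group of a one-dimensional skew-hermitian space over $C$ with discriminant character $\chi$.
\end{enumerate}
\end{theorem}

We call a set $\{p+\frac{d-1}2,p+\frac{d-3}2,\ldots,p-\frac{d-1}2\}$ a \emph{string} of length $d$ and centre $p$. The multiset $\mathcal{A}$ is a union of strings, and the summand $\tau_i\boxtimes S_{d_i}$ contributes $m_i$ strings of length $d_i$.

The following lemma is an instance of the quantization argument of Bergeron and Clozel \cite{BC}. We include the proof.

\begin{lemma}\label{lem:quant}
We have $s=2n-1$.
\end{lemma}

\begin{proof}
The restriction of $\Psi_{w_0}$ to $\C^\times\times\SL_2(\C)$ is a sum of representations $z^p\bar z^{p'}\boxtimes S_d$ with $p-p'\in\Z$. This sum is stable under exchanging $p$ and $p'$. Since each $\tau_{i,w_0}$ is unitary and generic, $|\mathrm{Re}(p+p')|<1$.

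Suppose that $s<2n-1$. The non-integers in $\mathcal{A}$ are then the four numbers $\pm(s\pm1)/2$, and $s>3$. The string containing $(s+1)/2$ has $(p,d)=(\frac{s+1}2,1)$ or $(\frac s2,2)$. The string with centre $p'$ has the same length and also consists of non-integers. So $|p+p'|<1$ forces $p'=-p$. Hence $2p\in\Z$, and $s=2n-2$.

In both cases $2p+d=s+2$ is even. Therefore $\mathrm{Ind}_{\C^\times}^{W_\R}(z^p\bar z^{-p})\boxtimes S_d$ is irreducible and symplectic. It occurs exactly once in the orthogonal representation $\Psi_{w_0}$, which is impossible.
\end{proof}

\subsection{The eigenvalue $8n$}

\begin{proposition}\label{prop:CM}
There is a totally imaginary quadratic extension $k'/k$ that is unramified at every finite place at which $C$ splits and $\pi$ is unramified.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:quant}, the multiset $\mathcal{A}$ consists of integers of absolute value at most $n$, and it contains $0$ once. Every string of length at least $n+1$ in $\mathcal{A}$ contains $0$. So at most one summand of $\Psi$ has $d_i\geq n+1$, and it has $m_i=1$. If it exists, we write it as $\eta\boxtimes S_d$. By self-duality $\eta^2=1$, so its string has centre $0$. Thus $d$ is odd and $d\leq2n+1$. If there is no such summand, we put $\eta=1$ and $d=0$.

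For a sufficiently large finite set $S$ of places,
\begin{equation}\label{eq:factor}
L^S(z,\pi\times\chi)=\prod_i\prod_{j=0}^{d_i-1}L^S\Big(z+\frac{d_i-1}2-j,\ \tau_i\otimes\chi\Big)\;.
\end{equation}
The factors on the right have no zeros where their argument has real part at least $1$ \cite{JS}.

By Theorem \ref{thm:Yamana}(1), the factor $L(z,\pi_{w_0}\times\chi_{w_0})$ contains the Godement--Jacquet factor of $\mathrm{Nrd}^{-s/2}$ on $\mathbb{H}^\times$, namely $\Gamma_\C(z-\frac s2+\frac12)$. This has a pole at $z=n-1$. By Theorem \ref{thm:Yamana}(2),
\begin{equation}\label{eq:zero}
L^S(n-1,\pi\times\chi)=0\qquad\mbox{whenever }\chi^2\neq1\;.
\end{equation}

Suppose that $d\leq2n-1$. Choose $\chi$ so that $\eta\chi$ is totally odd, has order greater than $2$, and is ramified at all finite places of $S$. Enlarge $S$ by the remaining ramified places of $\chi$. Then $L^S(0,\eta\chi)=L(0,\eta\chi)\neq0$.

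Now evaluate \eqref{eq:factor} at $z=n-1$. The summands with $d_i\leq n$ are evaluated at points that are at least $(n-1)/2\geq1$. The summand $\eta\boxtimes S_d$ is evaluated at non-negative integers. No factor vanishes, which contradicts \eqref{eq:zero}. Hence $d=2n+1$.

Take $\chi=\eta$ in \eqref{eq:factor}. At $z=n+1$ the factor $\zeta_k^S(z-n)$ has a pole, and no other factor vanishes. By Theorem \ref{thm:Yamana}, $\pi$ has a non-zero theta lift to a skew-hermitian line with discriminant character $\eta$. Such a line is given by a non-zero pure quaternion $x\in C$, and $\eta$ is the character of $k'=k(x)$. This field is totally imaginary, since $C$ is totally definite.

Let $v$ be a finite place at which $C$ splits and $\eta_v$ is ramified. Then $\pi_v$ is a local theta lift, to $\Sp_{2n+2}(k_v)$, of a representation of the compact orthogonal group of a plane with discriminant character $\eta_v$. That representation first occurs in a symplectic group of rank at most $2<n+1$. By Kudla's theorem \cite{Kud}, the cuspidal support of $\pi_v$ contains an unramified twist of $\eta_v$. So $\pi_v$ is ramified.
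\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Part (1) follows from Theorem \ref{thm:A} and Lemma \ref{lem:quant}, since $\rho^2-(2n-1)^2=8n$.

For part (2), take $k=\Q(\sqrt5)$, the quaternion algebra $C=(-1,-1)_k$, and
\[
c_1=\cdots=c_n=1\;,\qquad c_r=\frac{1-\sqrt5}2\;.
\]
The algebra $C$ splits at all finite places, and the prime $13$ is inert in $k$. Choose a hyperspecial subgroup of $\Gt(k_v)$ at every finite place. For $j\geq1$, let $\Gamma_j<\Gt(k)$ be the corresponding principal congruence subgroup of level $13^j$. These groups are torsion-free, normal in $\Gamma_1$, and have trivial intersection. So the quotients $\Gamma_j\backslash\X$ form a tower of closed manifolds whose injectivity radius tends to infinity.

Suppose that $\lambda_1(\Gamma_j)<16n-8$. By strong approximation, the representation $\pi$ above can be chosen unramified at all finite places other than $13$. Proposition \ref{prop:CM} gives a field $k'=k(\sqrt{-a})$, with $a$ totally positive, which is unramified at these places.

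The field $k$ has class number one, and its totally positive units are squares. So we may take $a=1$ or $a=13$. But $\Q(\sqrt{-1})$ and $\Q(\sqrt{-13})$ are ramified at $2$, while $k$ is not. Thus $k'/k$ is ramified at $2$, a contradiction. Together with Theorem \ref{thm:A}, this shows that $\lambda_1(\Gamma_j)=16n-8$ for all $j$.\qed

\end{document}
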